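\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\braket}[2]{\langle #1|#2\rangle}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp pointwise decay from a commutator inequality]{Sharp pointwise decay from a commutator inequality with applications to star-shaped obstacles}
\author{Claude}
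\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal rate of local decay of waves under a single commutator inequality, with no regularity assumption. Outside any star-shaped obstacle in $\R^n$, $n\ge3$, bounded or not, this improves Morawetz's $t^{-2}$ law for the local energy to $t^{-4}$, and for $n=3$ it gives the Kato-Jensen estimate. The constants do not depend on the obstacle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Decay estimates which hold at each time, and at all energies including the thresholds, are harder to obtain than their time integrated versions. The basic example is the Kato-Jensen estimate \cite{JK} for $H=-\Delta+V$ in $\R^3$:
\[
\|\jap{x}^{-s}\e^{-\ii tH}P_c(H)\jap{x}^{-s}\|\le C\jap{t}^{-3/2},
\]
where $V$ decays rapidly, zero is a regular point, and $s$ is large. Sharp estimates of this kind are now available for asymptotically Euclidean operators with sufficiently differentiable coefficients and compact obstacles \cite{BB,OPT}. For waves and bounded potentials of size $\e^{-c|x|^\beta}$, a rate $\e^{-c't^\beta}$ is proved in \cite{LSV}. In these results $H$ is close to the Laplacian at infinity.

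Commutator methods require no reference operator. Under a strict Mourre estimate, the regularity of $H$ with respect to the conjugate operator $A$ is converted into decay \cite{JMP,HSS}. For instance, the class $C^{1+\mu}(A)$ gives the rate $t^{-\mu}$ on compact energy intervals free of thresholds \cite{BGS}. Georgescu, Larenas and Soffer \cite{GLS} proposed to obtain estimates of Kato-Jensen type, thresholds included, from an identity such as
\[
[H,\ii A]=2H.
\]
They proved the rate $t^{-1/2}$ for suitable states, and better rates for states which vanish at zero energy. Larenas and Soffer \cite{LS} allowed a Kato-smooth error in the identity, under a further condition on its commutator with $A$.

Many Hamiltonians satisfy only the inequality $[H,\ii A]\ge2H$, with no upper bound on the difference and no second commutator. The standard example is the Dirichlet Laplacian outside a star-shaped set, $A$ being the generator of dilations. The inequality is traditionally exploited through conformal multipliers. For the wave equation these give Morawetz's bound on the local energy \cite{Mo},
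\[
E_{\rm loc}(t)\le Ct^{-2}E(0),
\]
which Zachmanoglou \cite{Za} extended to boundaries going to infinity. For the Schr\"odinger equation the pseudo-conformal law \cite{GV} gives the rate $t^{-1}$. When the obstacle is bounded much more is true \cite{LMP}, but with constants depending on its size. For unbounded obstacles there are resolvent bounds in several settings, see e.g.\ \cite{IS,CD}, but we know of no improvement of these two rates for general star-shaped sets.

In this paper we find the rate which the inequality really implies. Our assumptions are:
\begin{itemize}
\item[a)] $H=-\partial_r^2+P(r)$ on the half-line, where the $P(r)$ are nonnegative closed forms on a Hilbert space;
\item[b)] $P(r)/\omega(r)$ is nonincreasing, where $\omega$ is a given profile such as $r^{-\mu}$, $\e^{-r^\beta}$ with $\beta<1$, or $1/\log(\e+r)$.
\end{itemize}
Formally $[H,\ii A]=2H-2P-rP'$, so b) is a lower bound on the first commutator. For $\omega=r^{-2}$ it reads $[H,\ii A]\ge2H$. Let $\chi_a$ be the indicator function of $r<a$. We prove that
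\begin{equation}\label{eq:intro}
\|\chi_a\cos(t\sqrt H)\chi_a\|\le C\,\omega(t/2),
\end{equation}
with $C$ independent of $P$ (Theorem \ref{th:main}), and that this is optimal for every profile (Theorem \ref{th:opt}). For $\omega=r^{-\mu}$ we deduce the Schr\"odinger rate $t^{-\min(\mu,n/2)}$ in dimension $n\ne2\mu$ (Theorem \ref{th:sch}). For every star-shaped obstacle we obtain, with universal constants,
\begin{gather*}
E_{\rm loc}(t)\le Ct^{-4}E(0)\qquad(n\ge3),\\
\|\jap{x}^{-s}\e^{-\ii tH}\jap{x}^{-s}\|\le C_s\jap{t}^{-3/2}\qquad(n=3,\ s>3/2).
\end{gather*}
The theory also covers rough repulsive potentials of any size, hard spheres uniformly in their number, and metrics which have no limit at infinity.

The main new ingredient is a monotonicity formula (Proposition \ref{pr:mon}). Morawetz identities and the $r^p$ method of \cite{DR} measure the incoming part of an outgoing solution in $L^2$. We measure it with the \emph{inverse} of $P(r)$, a device whose scalar ancestor is the Sonin-P\'olya function \cite[\S7.31]{Sz}. This confines the Dirichlet-to-Neumann map to a kind of Weyl disc of size $P(r)$. It follows that removing $P$ beyond $r=R$ changes the cutoff resolvent by only $\mathcal O(\omega(R))$, even below the real axis. Summing over a sequence of such truncations gives \eqref{eq:intro}.

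Our estimates are local in space, and we make no claim about $L^1\to L^\infty$ bounds. Remark \ref{re:sharp} says which of the exponents are shown to be optimal.

\section{Monotone Hamiltonians}\label{s:class}

A \emph{profile} is a positive function $\omega\in C^2(0,\infty)$, tending to zero at infinity, such that
\[
\gamma:=-\frac{\omega'}{2\omega}
\]
is positive and convex, and $r^\varepsilon\gamma(r)$ is nonincreasing for large $r$, for some $\varepsilon>0$. Then $\gamma$ decreases strictly to zero. The functions $r^{-\mu}$ and $(\log(\e+r))^{-\mu}$ with $\mu>0$ are profiles. So are $\e^{-r^\beta}$ with $0<\beta<1$, and all products of profiles.

Let $\ck$ be a separable Hilbert space with norm $|\cdot|$, and let $\ch=L^2(\R_+;\ck)$. Scalar products are antilinear in the first variable. For $r>0$ let $P(r)$ be a closed nonnegative quadratic form on $\ck$. It need not be densely defined, and we give it the value $+\infty$ off its domain. We assume that
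\begin{equation}\label{eq:hyp}
r\mapsto P(r)[\xi]/\omega(r)\ \text{ is nonincreasing for each }\xi\in\ck.
\end{equation}
The form
\[
\fh[u]=\int_0^\infty\big(|u'(r)|^2+P(r)[u(r)]\big)\dd r,\qquad u\in H^1_0(\R_+;\ck),
\]
is closed by Fatou's lemma. It defines a self-adjoint operator $H\ge0$ in the closure $\ch_0$ of its domain. We extend functions of $H$ by zero on $\ch_0^\perp$, and note that $\ch_0$ is invariant under multiplication by bounded functions of $r$. The class of these operators is denoted by $\cm(\omega)$.

We call $H\in\cm(\omega)$ \emph{elementary} if $\dim\ck<\infty$ and there is $r_0>0$ such that $P(r)$ has domain $\{0\}$ for $r<r_0$ and is a positive definite $C^1$ matrix on $[r_0,\infty)$. Then $H$ is a system of ordinary differential operators with a Dirichlet condition at $r_0$, and \eqref{eq:hyp} means
\begin{equation}\label{eq:P}
P'\le-2\gamma P,\qquad\text{or equivalently}\qquad (P^{-1})'\ge2\gamma P^{-1}.
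\end{equation}

\begin{lemma}\label{lm:red}
Let $\varphi$ be bounded and continuous on $[0,\infty)$, and let $\alpha_1,\alpha_2$ be bounded functions of $r$. If $\|\alpha_1\varphi(H)\alpha_2\|\le c$ for all elementary $H\in\cm(\omega)$, then the same holds for all $H\in\cm(\omega)$.
\end{lemma}

\begin{proof}
If $(H_j+1)^{-1}\to(H+1)^{-1}$ strongly, then $\varphi(H_j)f\to\varphi(H)f$ for $f\in\ch_0$, so the estimate passes to the limit. We use three successive approximations, all of which preserve \eqref{eq:hyp}.

First we restrict $\fh$ to functions vanishing on $(0,r_0)$. By Hardy's inequality, the union of these domains over $r_0>0$ is a core. Next, for $r\ge r_0$, we replace $B=P/\omega$ by the bounded forms $\inf_\eta(B[\eta]+j|\xi-\eta|^2)$, which increase to $B[\xi]$. In both cases the resolvents converge by the monotone convergence theorems for forms \cite{Si}.

Finally, if $B$ is bounded, we replace it by $\pi B\pi+1/j$, with $\pi$ a finite rank projection, and mollify in $r$. The potentials converge boundedly and strongly, and the resulting operators are direct sums of elementary ones.
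\end{proof}

In particular waves propagate with speed at most one:
\begin{equation}\label{eq:fs}
(1-\chi_{a+|t|})\cos(t\sqrt H)\chi_a=0.
\end{equation}
\emph{No constant in the upper bounds below depends on $\ck$, $P$ or $r_0$.}

\section{A monotonicity formula}\label{s:mon}

In this section $H$ is elementary and $a>0$ is fixed. Constants may depend on $\omega$ and $a$. We assume $r_0<a$, since otherwise $\chi_a$ vanishes on $\ch_0$.

For $R>a$ let $H_R$ be obtained from $H$ by setting $P=0$ on $(R,\infty)$, and let $G_R(\lambda)=(H_R-\lambda^2)^{-1}$ for $\im\lambda>0$. If $f=\chi_af$, then $u=G_R(\lambda)f$ and $w=u'-\ii\lambda u$ solve on $[r_0,R]$ the problem
\begin{equation}\label{eq:sys}
u'=\ii\lambda u+w,\qquad w'=-\ii\lambda w+Pu-f,\qquad u(r_0)=0,\quad w(R)=0.
\end{equation}
This problem continues $G_R(\lambda)\chi_a$ meromorphically to $\C$, and the adjoint of $\chi_aG_R(\lambda)\chi_a$ is $\chi_aG_R(-\bar\lambda)\chi_a$. We always write
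\[
\lambda=k-\ii\sigma,\qquad \delta=\gamma(R)-\sigma,\qquad p=\braket{u}{Pu},
\]
and we assume $\delta>0$. Put $\Omega(r)=\omega(r)\e^{2\sigma r}$ for $r\le R$ and $\Omega(r)=\Omega(R)\e^{-2\delta(r-R)}$ for $r\ge R$. Then $\ell=-\Omega'/\Omega$ is continuous, nonincreasing and at least $2\delta$. It equals $2(\gamma-\sigma)$ on $(0,R]$. Define
\[
\nu(r)=\frac1{\Omega(r)}\int_r^\infty\e^{2\ii k(s-r)}\Omega(s)\dd s,\qquad
\theta=\re\frac1\nu,\qquad N=|\nu|\Omega.
\]
Lemma \ref{lm:app}, applied to $\eta(s)=\e^{2\delta s}\Omega(r+s)/\Omega(r)$ at the point $2\delta-2\ii k$, shows that $\nu\neq0$ and
\begin{equation}\label{eq:nu}
\theta\ge2\delta,\qquad|\nu|\le|\delta-\ii k|^{-1}.
\end{equation}
Moreover
\begin{equation}\label{eq:nu2}
\nu'=(\ell-2\ii k)\nu-1,\qquad N'=-\theta N.
\end{equation}
Neither $\theta$ nor $N$ changes if $\lambda$ is replaced by $-\bar\lambda$.

\begin{proposition}\label{pr:mon}
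Let $2a\le R'\le R$, and let $(u,w)$ solve \eqref{eq:sys} with $R'$ in place of $R$. Set
\[
\xi=P^{1/2}u+\nu^{-1}P^{-1/2}w,\qquad Z=p-|\xi|^2.
\]
Then on $[a,R']$
\begin{equation}\label{eq:mon}
\Big(\frac Z\Omega\Big)'\le-\frac{2\theta}\Omega\big(|w|^2+|\xi|^2\big)
\qquad\text{and}\qquad|P^{-1/2}w|\le2|\nu|\sqrt p.
\end{equation}
If $K=a^{-1}\int_a^{2a}p\,\Omega^{-1}\dd r$, then
\begin{equation}\label{eq:K}
0\le\frac Z\Omega\le K\ \text{ on }[2a,R'],\qquad
\int_{2a}^{R'}\frac{2\theta}\Omega\big(|w|^2+|\xi|^2\big)\dd r\le K.
\end{equation}
\end{proposition}

\begin{proof}
Let $y=\braket{w}{P^{-1}w}$ and $z=\braket uw$. On $[a,R']$ we have $f=0$. Since $\ii\lambda=\sigma+\ii k$, we get from \eqref{eq:sys} and \eqref{eq:P}
\[
y'\ge\ell y+2\re z,\qquad z'=-2\ii kz+|w|^2+p.
\]
By \eqref{eq:nu2}, $(\bar\nu z)'=\ell\bar\nu z-z+\bar\nu(|w|^2+p)$. Hence $Y=y+2\re(\bar\nu z)$ satisfies
\[
Y'\ge\ell Y+2\theta|\nu|^2(|w|^2+p).
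\]
Now $Z=-|\nu|^{-2}Y$, and the logarithmic derivative of $|\nu|^2\Omega=N^2/\Omega$ is $\ell-2\theta$. Therefore
\[
\Big(\frac Z\Omega\Big)'=-\frac{Y'-(\ell-2\theta)Y}{|\nu|^2\Omega}\le-\frac{2\theta}\Omega\big(|w|^2+p-Z\big),
\]
which is the first inequality. Since $w(R')=0$ we have $Z(R')=0$, so $Z\ge0$ on $[a,R']$. Thus $|\xi|\le\sqrt p$, which gives the second inequality. Finally $Z\le p$, so $Z(2a)/\Omega(2a)\le K$ by monotonicity, and \eqref{eq:K} follows by integration.
\end{proof}

To bound $K$ we use the classical Morawetz multiplier. Its errors at large $r$ will be absorbed with the help of \eqref{eq:K}. Fix $M=16/(1-2^{-\varepsilon})$. We say that $\lambda$ is \emph{admissible for $R$} if
\begin{equation}\label{eq:adm}
|\sigma|\le1\qquad\text{and}\qquad\gamma(R)\le M\delta\,(1+R\gamma(R)).
\end{equation}
If $\gamma(R)\le1$, the admissible points form a horizontal strip which contains $-1\le\sigma\le\gamma(R)/2$.

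\begin{lemma}\label{lm:int}
There are $R_*>3a$ and $C$ with the following property. If $R_*\le R'\le R$ and $\lambda$ is admissible for $R$, then $\lambda$ is not a pole of $G_{R'}\chi_a$, and for $f=\chi_af$ the function $u=G_{R'}(\lambda)f$ satisfies
\[
\int_{r_0}^{3a}\big(|w|^2+p+(1+|\lambda|^2)|u|^2\big)\dd r\le C\|f\|^2.
\]
In particular $K\le C\|f\|^2$.
\end{lemma}

\begin{proof}
It suffices to prove the bound away from the poles, since it then excludes them. Take $R_*$ so large that $6\gamma(R_*)\le\gamma(3a)$. By \eqref{eq:sys} and \eqref{eq:P},
\[
(|w|^2-p)'\ge-2\sigma|w|^2+\ell p-2|w||f|.
\]
Let $g=\min(\gamma,\gamma(3a))-\sigma$. Define $\phi$ by $\phi'=g\phi$ and $\phi=\Omega^{-1/2}$ on $[3a,R]$. The function $|w|^2-p$ is nonnegative at $r_0$ and nonpositive at $R'$, and $\ell\ge2g>0$. Integrating the derivative of $\phi(|w|^2-p)$, we obtain
\[
\int_{r_0}^{R'}\phi\,\big((g-2\sigma)|w|^2+gp\big)\dd r\le2\int_{r_0}^a\phi|w||f|\dd r.
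\]
On $(r_0,3a)$ the weight $\phi$ is comparable to $1$, and both $g$ and $g-2\sigma$ are at least $\gamma(3a)/2$. Define $\rho\in(3a,R)$ by $\gamma(\rho)=3\gamma(R)$. On $(3a,R)$ we have $g-2\sigma=\gamma-3\sigma$. This is nonnegative for $r\le\rho$, and at least $-2\gamma(R)$ for $r\ge\rho$. Thus $I=\int_{r_0}^{3a}(|w|^2+p)\dd r$ satisfies
\[
I\le C\|f\|^2+C\gamma(R)\,\Omega(\rho)^{1/2}\int_{2a}^{R'}\frac{|w|^2}\Omega\dd r
\le C\|f\|^2+C(1+R\gamma(R))\,\Omega(\rho)^{1/2}I.
\]
Here we used \eqref{eq:K}, \eqref{eq:nu}, \eqref{eq:adm} and $K\le CI$.

As $R\to\infty$ we have $\rho\to\infty$, and the monotonicity of $r^\varepsilon\gamma$ gives $\rho\ge3^{-1/\varepsilon}R$. Since $\gamma\ge3\gamma(R)$ on $(0,\rho]$, we also have $\omega(\rho)\le C\e^{-6\gamma(R)\rho}$. Hence $\Omega(\rho)\le C\omega(\rho)^{1/3}\e^{-2\gamma(R)\rho}$ and
\[
(1+R\gamma(R))\,\Omega(\rho)^{1/2}\le C\omega(\rho)^{1/6}\to0.
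\]
So $I\le C\|f\|^2$ if $R_*$ is large.

In the rest of the proof norms are taken over $(r_0,3a)$. The first equation in \eqref{eq:sys} gives $\|u\|\le C\|w\|$. The current $J=\im\braket u{u'}=k|u|^2+\im\braket uw$ vanishes at $r_0$, and
\[
J'=2k\sigma|u|^2-\im\braket uf=2\sigma J-\im\braket u{2\sigma w+f}.
\]
So $|J|\le C\|u\|\|f\|$. It follows that $|k|\|u\|^2\le C\|u\|\|f\|$.
\end{proof}

\begin{proposition}\label{pr:trunc}
If $R_*\le R'\le R$ and $\lambda$ is admissible for $R$, then
\[
\|\chi_a(G_R(\lambda)-G_{R'}(\lambda))\chi_a\|\le C\,\frac{\omega(R')\,\e^{2\sigma R'}}{|\delta-\ii k|}.
\]
\end{proposition}

\begin{proof}
Let $f,g$ be unit vectors supported in $r\le a$. Put $u=G_R(\lambda)f$ and $v=G_{R'}(-\bar\lambda)g$, and label the associated functions by $u$ and $v$. By Green's formula, at each point of $[a,R']$,
\[
W:=\braket g{(G_R(\lambda)-G_{R'}(\lambda))f}=\braket v{u'}-\braket{v'}u=\braket v{w_u}-\braket{w_v}u.
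\]
So \eqref{eq:mon} gives, at each such point,
\begin{equation}\label{eq:W}
|W|\le2|\nu|(p_u+p_v)=2N\,\frac{p_u+p_v}\Omega.
\end{equation}
Recall that $N$ is decreasing. If $N(2a)\le2N(R')$, we average \eqref{eq:W} over $[2a,3a]$ and use Lemma \ref{lm:int}. Otherwise there is $r_1\in(2a,R')$ with $N(r_1)=2N(R')$, so that $\int_{r_1}^{R'}\theta\dd r=\log2$. We then average over $[r_1,R']$ with weight $\theta$. For both $u$ and $v$, \eqref{eq:K} gives
\[
\int_{r_1}^{R'}\frac{\theta p}\Omega\dd r=\int_{r_1}^{R'}\frac{\theta\,(Z+|\xi|^2)}\Omega\dd r\le2K\le C.
\]
In either case $|W|\le CN(R')$, and we conclude by \eqref{eq:nu}.
\end{proof}

For $\omega=r^{-2}$ and real $\lambda$, this bounds the error made by imposing a first order absorbing condition on a sphere. See \cite{GaLS} for high frequency estimates of such errors outside smooth compact obstacles.

\section{Monotonicity and decay}\label{s:decay}

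\begin{theorem}\label{th:main}
For each profile $\omega$ and each $a>0$ there is $C$ such that
\[
\|\chi_a\cos(t\sqrt H)\chi_a\|\le C\,\omega(t/2)\qquad\text{for all }H\in\cm(\omega),\ t>0.
\]
\end{theorem}

We first express the propagator through the resolvent. To avoid a loss of derivatives we use a cutoff in time, as in \cite{Vo}. Let $H$ be elementary and let $f,g$ be unit vectors supported in $r\le a$. We use Section \ref{s:mon} with $a+1$ in place of $a$. We enlarge $R_*$ so that $\gamma(R_*)\le1$ and $r^\varepsilon\gamma$ is nonincreasing on $[R_*,\infty)$.

For $R\ge R_*$ put $S_R(t)=\sin(t\sqrt{H_R})/\sqrt{H_R}$ and $S_R^+=1_{t>0}S_R$. Take a smooth real $\zeta$, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$, and set
\[
F=(\partial_t^2+H_R)(\zeta S_R)=2\zeta'\dot S_R+\zeta''S_R,\qquad\widehat F(\lambda)=\int_0^1\e^{\ii\lambda t}F(t)\dd t.
\]
By finite propagation speed, $\widehat F(\lambda)f$ is supported in $r\le a+1$ and does not depend on $R$. We have $F*S_R^+=\zeta S_R$, and hence $F*S_R^+*F=S_R$ for $t>2$. The Laplace transform of $S_R^+$ is $G_R$. So for $t>2$
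\begin{equation}\label{eq:rep}
\begin{gathered}
\braket g{S_R(t)f}=\frac1{2\pi}\int_{\im\lambda=1}\e^{-\ii\lambda t}\,\Phi_R(\lambda)\dd\lambda,\\
\Phi_R(\lambda)=\braket{\widehat F(-\bar\lambda)g}{G_R(\lambda)\widehat F(\lambda)f}.
\end{gathered}
\end{equation}
The formula for $\dot S_R=\cos(t\sqrt{H_R})$ has an extra factor $-\ii\lambda$.

Uniformly for $|\sigma|\le1$, the function $b(\lambda)=\|\widehat F(-\bar\lambda)g\|\|\widehat F(\lambda)f\|$ is bounded and tends to zero as $|k|\to\infty$. By Plancherel's theorem, $\int b\dd k\le C$. In view of Lemma \ref{lm:int}, both integrals converge absolutely and may be moved to any admissible line.

\begin{proof}[Proof of Theorem \ref{th:main}]
We may assume that $H$ is elementary and $t$ is large. Let $R_*\le R'\le R$, and let the line $\im\lambda=-\sigma$ be admissible for $R$. Since $|\lambda|\le|\delta-\ii k|+\gamma(R)$,
\[
\int\frac{|\lambda|\,b(\lambda)}{|\delta-\ii k|}\dd k\le C+C\gamma(R)\log(2+1/\delta)\le C.
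\]
The last step holds because $1/\delta\le M(R+1/\gamma(R))$ and $\gamma(R)\le CR^{-\varepsilon}$. Proposition \ref{pr:trunc} now gives
\begin{equation}\label{eq:step}
\|\chi_a(\dot S_R(t)-\dot S_{R'}(t))\chi_a\|\le C\,\omega(R')\,\e^{-\sigma(t-2R')}.
\end{equation}
In the same way Lemma \ref{lm:int} gives $\|\chi_a\dot S_{R_*}(t)\chi_a\|\le C\e^{-\gamma(R_*)t/2}$. This is $\mathcal O(\omega(t/2))$ because $\gamma\to0$.

Let $T=t/2+a$. By finite propagation speed, $\chi_a\cos(t\sqrt H)\chi_a=\chi_a\dot S_T(t)\chi_a$. It remains to pass from $R_*$ to $T$ by suitable steps. The function
\[
D(R)=\int_R^T(\gamma(R)-\gamma(r))\dd r=\int_R^T(T-r)|\gamma'(r)|\dd r
\]
is strictly decreasing. Define $T=R_0>R_1>\dots>R_m=R_*$ by $D(R_j)=j$ for the integers $0\le j<D(R_*)$, where $m$ is the number of these integers. We apply \eqref{eq:step} with
\[
R=R_j,\qquad R'=R_{j+1},\qquad\delta_j=\frac{j+1}{4T},\qquad\sigma_j=\gamma(R_j)-\delta_j.
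\]
Let us check \eqref{eq:adm}. Since $j\le T\gamma(R_*)\le T$, we have $|\sigma_j|\le1$. The second condition is
\[
4T\gamma(R_j)\le M(j+1)(1+R_j\gamma(R_j)).
\]
This is clear if $R_j\ge T/4$. If $R_j<T/4$, it follows from
\[
j\ge\int_{T/2}^T(\gamma(R_j)-\gamma(r))\dd r\ge(1-2^{-\varepsilon})\gamma(R_j)\,T/2.
\]

The right hand side of \eqref{eq:step} is at most $C\omega(T)\e^{2X_j}$, where
\[
X_j=\int_{R_{j+1}}^T(\gamma-\sigma_j)\dd r=\delta_j(T-R_{j+1})-j+\int_{R_{j+1}}^{R_j}(r-R_{j+1})|\gamma'|\dd r.
\]
As $|\gamma'|$ is nonincreasing, the last integral is at most
\[
\int_{R_{j+1}}^{R_j}(R_j-r)|\gamma'|\dd r\le D(R_{j+1})-D(R_j)\le1.
\]
So $X_j\le(5-3j)/4$, and the sum over $j$ is bounded by $C\omega(T)\le C\omega(t/2)$.
\end{proof}

The bound is attained by the echo from a step of $P$ at distance about $t/2$.

\begin{theorem}\label{th:opt}
For each profile $\omega$ and each $a>0$ there are $H\in\cm(\omega)$ and $c>0$ such that, for all large $t$,
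\[
\sup_{t\le t'\le t+1}\|\chi_a\cos(t'\sqrt H)\chi_a\|\ge c\,\omega(t/2).
\]
\end{theorem}

\begin{proof}
Let $V=\omega/(2\omega(a/4))$. Let $H$ be the direct sum, over all rational $h,R>0$, of the scalar operators $L=-\partial_r^2+h^{-2}V\chi_R$. For $r\ge a/4$ put
\[
v=\sqrt{1-V},\qquad\tau(r)=\int_R^r\frac{\dd r'}{v},\qquad\Theta(r)=\int_R^rv\dd r',\qquad\Gamma=\frac{v(R)-1}{v(R)+1}.
\]
Given a large $t$, choose $R$ such that $s_0=-\tau(a/2)$ satisfies $t<2s_0<t+1$. Then $a<R\le(t+1+a)/2$, and so $|\Gamma|\ge V(R)/4\ge c\,\omega(t/2)$. We keep $R$ fixed and let $h\to0$.

Take $\beta\in C_c^\infty(-a/8,a/8)$ with $\|\beta\|_{L^2}=1$. For times $|s|\le s_0+a/16$ define
\[
u_h(s,r)=\e^{-\ii s/h}\begin{cases}
v^{-1/2}\big(\e^{\ii\Theta/h}\beta(s-\tau)+\Gamma\e^{-\ii\Theta/h}\beta(s+\tau)\big),&a/4<r<R,\\
v(R)^{-1/2}(1+\Gamma)\,\e^{\ii(r-R)/h}\beta(s-r+R),&r>R.
\end{cases}
\]
This function vanishes near $r=a/4$, and we extend it by zero. It is continuous at $R$, and by the choice of $\Gamma$ the jump of $u_h'$ has no term of order $1/h$. The eikonal and transport equations hold on both sides of $R$. Hence
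\[
(\partial_s^2+L)u_h=\e^{-\ii s/h}\beta_1(s)\delta_{r=R}+\mathcal O_{L^2}(1),
\]
with $\beta_1$ smooth and independent of $h$. We cancel the singular term by adding $h\e^{-\ii s/h}\beta_1(s)\psi((r-R)/h)$, where $\psi$ is compactly supported, smooth off zero, and equal to $|x|/2$ near zero. The remaining error is $\mathcal O_{L^2}(h^{-1/2})$. Let $u$ be the exact solution with the same Cauchy data at time $-s_0$. By the energy inequality, the solution $U=\ii h\partial_su$ satisfies $U=u_h+\mathcal O_{L^2}(h^{1/2})$.

Put $h'=\pi h/2$. Two applications of $U(s+s')+U(s-s')=2\cos(s'\sqrt L)U(s)$ give
\[
U(s_0)-U(s_0+2h')=2\cos(2s_0\sqrt L)U(-s_0)-2\cos((2s_0+h')\sqrt L)U(h'-s_0).
\]
Up to $o(1)$, the vectors $U(-s_0)$ and $U(h'-s_0)$ have norm one and are supported in $r<a$. The left hand side is $2u_h(s_0)+o(1)$, and $\|\chi_au_h(s_0)\|=|\Gamma|$. So $\|\chi_a\cos(t'\sqrt L)\chi_a\|\ge|\Gamma|/2-o(1)$ for $t'=2s_0$ or for $t'=2s_0+h'$.
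\end{proof}

\section{Power profiles}\label{s:power}

Now let $\omega=r^{-\mu}$ with $\mu>0$. The class $\cm(r^{-\mu})$ is invariant under the scaling $P\mapsto a^2P(a\,\cdot)$, and it grows when $\mu$ decreases. In this section constants are independent of $a$.

We use \eqref{eq:rep} with $a=1$ and dyadic radii. For $t$ in a bounded set and $m$ large,
\begin{equation}\label{eq:tel}
\chi_1\frac{\sin(t\sqrt H)}{\sqrt H}\chi_1=\chi_1S_{R_*}(t)\chi_1+\sum_{R=2R_*,4R_*,\dots,2^mR_*}\chi_1(S_R(t)-S_{R/2}(t))\chi_1.
\end{equation}
In the term of index $R$ we integrate over the line $\sigma=\gamma(R)/4=\mu/(8R)$, where $\delta=3\sigma$. On this line Proposition \ref{pr:trunc} gives
\begin{equation}\label{eq:Phi}
|\lambda|\,|\Phi_R(\lambda)-\Phi_{R/2}(\lambda)|\le CR^{-\mu}\,b(\lambda).
\end{equation}
By Lemma \ref{lm:int}, the first term of \eqref{eq:tel} obeys the same bound with $R=R_*$. We fix $\psi\in C_c^\infty(1/2,2)$ with $\sum_{j\in\mathbb Z}\psi(2^{-j}x)=1$ for $x>0$.

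\begin{proposition}\label{pr:mult}
Let $\varphi$ be an even bounded continuous function on $\R$ whose Fourier transform vanishes on $(-L,L)$. Then for all $H\in\cm(r^{-\mu})$ and $a>0$
\[
\|\chi_a\varphi(\sqrt H)\chi_a\|\le C_\mu(a/L)^\mu\|\varphi\|_\infty.
\]
\end{proposition}

\begin{proof}
We may assume that $a=1$, that $L$ is large, and that $H$ is elementary. We may also assume that $\varphi$ is a Schwartz function. Indeed, multiply $\varphi$ by a Schwartz function with small Fourier support, mollify, and use bounded pointwise convergence. Then $\varphi(\sqrt H)$ is the sum over dyadic $T\ge L/2$ of
\[
\frac1\pi\int\hat\varphi(t)\psi(t/T)\cos(t\sqrt H)\dd t.
\]
We insert the time derivatives of \eqref{eq:tel} and \eqref{eq:rep}. This produces the factor
\[
\int\hat\varphi(t)\,\psi(t/T)\,\e^{-\sigma t}\,\e^{-\ii kt}\dd t.
\]
It is bounded by $C\e^{-\sigma T/4}\|\varphi\|_\infty$, because the Fourier transform of $\psi(t/T)\e^{-\sigma t}$ has $L^1$ norm $\mathcal O(\e^{-\sigma T/4})$. By \eqref{eq:Phi}, the contribution of $T$ is at most
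\[
C\|\varphi\|_\infty\sum_RR^{-\mu}\e^{-\mu T/(32R)}\le CT^{-\mu}\|\varphi\|_\infty.
\]
It remains to sum over $T$.
\end{proof}

The threshold enters through an integer $d\ge3$ such that
\begin{equation}\label{eq:d}
P(r)\ge c_d\,r^{-2},\qquad c_d=(d-1)(d-3)/4.
\end{equation}
This always holds with $d=3$.

\begin{theorem}\label{th:sch}
Let $H\in\cm(r^{-\mu})$ satisfy \eqref{eq:d}, and let $\kappa=\min(\mu,d/2)$. Then
\begin{equation}\label{eq:pitt}
\|r^{-s}\e^{-\ii tH}r^{-s}\|\le C|t|^{-s}\qquad\text{for }0\le s<\kappa.
\end{equation}
If $\mu\ne d/2$, then for all $a,b>0$ and $s>\kappa$
\begin{equation}\label{eq:KJ}
\|\chi_a\e^{-\ii tH}\chi_b\|\le C(ab/|t|)^\kappa,\qquad
\|\jap r^{-s}\e^{-\ii tH}\jap r^{-s}\|\le C\jap t^{-\kappa}.
\end{equation}
The constants depend only on $\mu$, $d$ and $s$.
\end{theorem}

\begin{proof}
The operator $H$ is the form sum of $-\partial_r^2+c_dr^{-2}$ and of a nonnegative form acting pointwise in $r$. The scalar operator $L_d=-\partial_r^2+c_dr^{-2}$ is the radial Laplacian of $\R^d$ conjugated by $r^{(d-1)/2}$. Trotter's formula for arbitrary nonnegative closed forms \cite{Ka} gives $|\e^{-\tau H}f|\le\e^{-\tau L_d}|f|$, and hence $\|\chi_a\e^{-\tau H}\|\le C(a^2/\tau)^{d/4}$. So $\|\chi_a1_{[0,k]}(\sqrt H)\|\le C(ak)^{d/2}$, and in particular zero is not an eigenvalue.

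Choose a real even Schwartz function $\vartheta$, positive on $[-2,2]$, with Fourier transform supported in $[-1,1]$. The preceding bound and \eqref{eq:fs}, used as in \cite{CGT}, give
\[
\|\vartheta(\sqrt H/k)\chi_a\|\le C\Lambda(ak),\qquad(1-\chi_{a+1/k})\vartheta(\sqrt H/k)\chi_a=0,
\]
where $\Lambda(x)=\min(1,x^{d/2})$.

Let $\mu\ne d/2$. To prove the first estimate in \eqref{eq:KJ} we may assume that $t>0$, $a\le b$ and $\tau:=ab/t\le1$. For dyadic $k$ put
\[
\varphi_k(x)=\e^{-\ii tx^2}\psi(|x|/k)\,\vartheta(x/k)^{-2},\qquad\rho=b+1/k.
\]
Then
\begin{equation}\label{eq:sum}
\|\chi_a\e^{-\ii tH}\chi_b\|\le C\sum_k\Lambda(ak)\Lambda(bk)\,\|\chi_\rho\varphi_k(\sqrt H)\chi_\rho\|.
\end{equation}
By nonstationary phase, $\hat\varphi_k=\mathcal O(k(k^2t)^{-j})$ on $[-kt/2,kt/2]$ for every $j$. So if $kt\ge\rho$, then $\varphi_k$ differs by $\mathcal O((k^2t)^{-\mu})$ in the supremum norm from an even function whose Fourier transform vanishes on $(-kt/4,kt/4)$. By Proposition \ref{pr:mult},
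\[
\|\chi_\rho\varphi_k(\sqrt H)\chi_\rho\|\le C\min\big(1,(\rho/kt)^\mu\big).
\]
Set $x=abk^2$ if $k\le1/b$, and $x=ak$ if $k>1/b$. In both ranges the term of index $k$ in \eqref{eq:sum} is at most $C\Lambda(x)\min(1,(\tau/x)^\mu)$, and $x$ runs through a geometric progression. The sum is therefore $\mathcal O(\tau^\kappa)$.

The weighted estimates follow by dyadic decomposition in $r$. For \eqref{eq:pitt} with $s>0$, apply Schur's test to the matrix $(ab)^{-s}\min(1,\tau^\kappa)=t^{-s}\min(\tau^{-s},\tau^{\kappa-s})$, indexed by dyadic $a,b$. If $\mu=d/2$, first decrease $\mu$ slightly.
\end{proof}

\begin{remark}
For $\mu\ne d/2$ we also get the Klein-Gordon estimate $\|\chi_1\e^{-\ii t\sqrt{H+1}}\chi_1\|\le C\jap t^{-\kappa}$. The pieces with $k\le1$ are treated as above, since the derivative of their phase is comparable to $kt$. The Fourier transform of a piece with $k>1$ is $\mathcal O(k(kt)^{-j})$ on $[-t/4,t/4]$. So one may apply Proposition \ref{pr:mult} once, with $L=t/8$, to the sum of these pieces, up to an error $\mathcal O(t^{1-j})$.
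\end{remark}

\section{Decay of the local energy}\label{s:energy}

In this section $\omega=r^{-2}$. For a finite energy solution of $\ddot u+Hu=0$ let
\[
E_a(t)=\int_0^a\big(|\dot u|^2+|u'|^2+P[u]\big)\dd r.
\]

\begin{theorem}\label{th:energy}
There is an absolute constant $C$ such that, for all $H\in\cm(r^{-2})$ and all solutions with Cauchy data supported in $r\le a$,
\[
E_a(t)\le C\,(a/t)^4\,E_a(0).
\]
\end{theorem}

Besides Theorem \ref{th:main} we need a bound for $S(t)=\sin(t\sqrt H)/\sqrt H$. A direct use of \eqref{eq:Phi} would lose a logarithm at low frequency. We avoid this loss by a comparison with the static solution.

\begin{lemma}\label{lm:sin}
If $H\in\cm(r^{-2})$, then $\|\chi_aS(t)\chi_a\|\le Ca^3t^{-2}$.
\end{lemma}

\begin{proof}
We may assume that $a=1$, that $t$ is large, and that $H$ is elementary. Since $\sum_RR^{-2}\e^{-t/(4R)}\le Ct^{-2}$, it suffices by \eqref{eq:tel} to show that $\int|\Phi_R-\Phi_{R/2}|\dd k\le CR^{-2}$ on the line $\sigma=1/(4R)$.

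Outside the set $\Sigma=\{8/R\le|k|\le1/2\}$ this follows from \eqref{eq:Phi}. On $\Sigma$ we may replace $\widehat F(\lambda)$ and $\widehat F(-\bar\lambda)$ by $\widehat F(0)$, by Proposition \ref{pr:trunc}, because the differences are $\mathcal O(|k|)$. We then average \eqref{eq:W} over $[R/4,R/2]$. This reduces the problem to
\begin{equation}\label{eq:goal}
\int_\Sigma\int_{R/4}^{R/2}r\,p\dd r\,\frac{\dd k}{|k|}\le C
\end{equation}
for $u=G_{R'}(\lambda)f$. Here $R'\in\{R/2,R\}$, and $f$ is a fixed unit vector supported in $r\le2$.

Let $Q[B]=r^2(P[B]-|B'|^2)$. If $B''+2\ii\lambda B'-PB=\varphi$, then $(r^2P)'\le0$ and $4\sigma r\le1$ give
\begin{equation}\label{eq:Q}
Q[B]'\le-r|B'|^2+2r^2|B'||\varphi|\le r^3|\varphi|^2.
\end{equation}
For $U=\e^{-\ii\lambda r}u$ we have $\varphi=-\e^{-\ii\lambda r}f$ and $U'(R')=0$. Thus $Q=Q[U]$ satisfies $Q'\le-r|U'|^2$ on $[2,R']$, and $Q(R')\ge0$. Put $\rho=1/|k|\in[2,R/8]$. Since $rP[U]=Q/r+r|U'|^2$, the inner integral in \eqref{eq:goal} is at most $CQ(2\rho)$.

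Let $u_0=G_{R'}(0)f$ and $q=r^2(P[u_0]+|u_0'|^2)$. Integrating the derivative of $r\re\braket{u_0}{u_0'}-\frac12|u_0|^2$ and using Lemma \ref{lm:int}, we find
\begin{equation}\label{eq:q}
\int_{r_0}^{R'}q\,\frac{\dd r}r\le\int_{r_0}^2r|u_0||f|\dd r\le C.
\end{equation}
The function $B=U-u_0$ vanishes at $r_0$, and its source is $\varphi=(1-\e^{-\ii\lambda r})f-2\ii\lambda u_0'$. By \eqref{eq:Q},
\[
Q[B]\le C\eta\ \text{ on }[r_0,2\rho],\qquad\text{where}\quad\eta=k^2\Big(1+\int_{r_0}^{2\rho}rq\dd r\Big).
\]
Let $r\in(\rho,2\rho]$ and $0<\alpha\le1$. We apply $|x+y|^2\le(1+\alpha/3)|x|^2+4|y|^2/\alpha$, first to $P^{1/2}(B+u_0)$ and then to $B'=U'-u_0'$. This gives
\[
Q\le\alpha r^2|U'|^2+C(q+\eta)/\alpha\le-\alpha rQ'+C(q+\eta)/\alpha.
\]
With $\alpha=(r-\rho)/(2r)$ this becomes $((r-\rho)^2Q)'\le Cr(q+\eta)$. Hence $Q(2\rho)\le C\eta$. Finally $\int_\Sigma\eta\dd k/|k|\le C$ by Fubini's theorem and \eqref{eq:q}. This proves \eqref{eq:goal}.
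\end{proof}

\begin{proof}[Proof of Theorem \ref{th:energy}]
By scaling and conservation of energy we may assume $a=1$ and $t\ge2$. Let $\zeta(r)$ be smooth and real, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$. Finite propagation speed and conservation of energy give, for $s\in[t-1,t]$,
\[
E_1(t)\le\|\zeta\dot u(s)\|^2+\fh[\zeta u(s)]
=2\|\zeta\dot u(s)\|^2+\|\zeta'u(s)\|^2-\tfrac12\partial_s^2\|\zeta u(s)\|^2.
\]
Averaging against a bump function in $s$, we get
\[
E_1(t)\le C\sup_{t-1\le s\le t}\big(\|\chi_3\dot u(s)\|^2+\|\chi_3u(s)\|^2\big).
\]
For data $(0,u_1)$ the result now follows from Theorem \ref{th:main} and Lemma \ref{lm:sin}.

For data $(u_0,0)$, Theorem \ref{th:main} and Poincar\'e's inequality give $\|\chi_3u(s)\|\le Cs^{-2}\|u_0'\|$. If $g=\chi_3g\in\ch_0$, then $\braket g{\dot u(s)}=-\fh(S(s)g,u_0)$. By the case already treated, with $a=3$, this is bounded by $Cs^{-2}\|g\|\,\fh[u_0]^{1/2}$.
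\end{proof}

\section{Applications}\label{s:apps}

In each example we only have to check \eqref{eq:hyp} and \eqref{eq:d}.

\subsection{Example 1: \textnormal{Star-shaped obstacles and repulsive potentials.}}

Let $n\ge3$, and let $D\subset\R^n$ be any open set with $\alpha D\subset D$ for all $\alpha\ge1$. Its complement is star-shaped, and may be unbounded and arbitrarily rough. Let $0<\mu\le2$, and let $V:D\to[0,\infty]$ be a Borel function with
\begin{equation}\label{eq:V}
V(\alpha x)\le\alpha^{-\mu}V(x)\qquad(\alpha\ge1).
\end{equation}
Let $H$ be the form sum of $V$ and the Dirichlet Laplacian of $D$. If $V=0$ we may take $\mu=2$.

The open sets $D_r=\{y\in S^{n-1}:ry\in D\}$ increase with $r$. The unitary map $\phi\mapsto u(r)=r^{(n-1)/2}\phi(r\,\cdot)$ brings $H$ to the form of Section \ref{s:class}, with $\ck=L^2(S^{n-1})$ and
\[
P(r)[\xi]=\int_{S^{n-1}}\Big(\frac{|\nabla\xi|^2+c_n|\xi|^2}{r^2}+V(ry)|\xi|^2\Big)\dd y,\qquad\xi\in H^1_0(D_r).
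\]
To identify the form domains it suffices to consider $V=0$. One inclusion follows by closure from $C_c^\infty(D\setminus\{0\})$. Conversely, take $u$ in the domain of $\fh$, cut it off near $0$ and $\infty$, and convolve it in $r$ with a mollifier supported in $(\epsilon,2\epsilon)$. The result is smooth in $r$ and takes its values in $H^1_0(D_{r-\epsilon})$. A partition of unity in $r$ shows that it corresponds to an element of $H^1_0(D)$.

Thus $H\in\cm(r^{-\mu})$, and \eqref{eq:d} holds with $d=n$. An integration by parts shows that the Euclidean energy in $|x|<a$ equals $E_a-\frac{n-1}{2a}|u(a)|^2$. Theorems \ref{th:sch} and \ref{th:energy} give the following.

\begin{theorem}\label{th:star}
The following estimates hold with constants independent of $D$ and $V$.
\begin{enumerate}
\item If $\mu=2$, then finite energy solutions of $\ddot\phi+H\phi=0$ with data supported in $|x|\le a$ satisfy
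\[
\int_{D\cap\{|x|<a\}}\big(|\dot\phi|^2+|\nabla\phi|^2+V|\phi|^2\big)(t,x)\dd x\le C\,(a/t)^4E,
\]
where $E$ is the total energy and $C$ is an absolute constant.
\item If $n=3$ and $\mu>3/2$, then $\|\jap x^{-s}\e^{-\ii tH}\jap x^{-s}\|\le C\jap t^{-3/2}$ for all $s>3/2$.
\item If $0\le s<\min(\mu,n/2)$, then $\||x|^{-s}\e^{-\ii tH}|x|^{-s}\|\le C|t|^{-s}$.
\end{enumerate}
\end{theorem}

Slower potentials are allowed too. If $\omega$ is a profile with $\gamma\le1/r$ and $V/\omega(|x|)$ is radially nonincreasing, then $H\in\cm(\omega)$, and Theorem \ref{th:main} applies.

\begin{remark}\label{re:sharp}
The scalar operators in the proof of Theorem \ref{th:opt} are the radial parts of Schr\"odinger operators in $\R^3$. So the exponent $4$ in (1) cannot be increased. These examples are potentials; we have not proved optimality among obstacles alone. The rate in (2) is that of the free Laplacian. For $\mu=2$ and $n=3,4$, the range of $s$ in (3) is also the full free range. When $\mu<d/2$, we do not claim that the exponent in \eqref{eq:KJ} is optimal.
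\end{remark}

\subsection{Example 2: \textnormal{Hard spheres.}}

Consider $N\ge2$ particles in $\R^3$, with configuration space
\[
D=\{x\in\R^{3N}:|x_i-x_j|>a_{ij}\text{ for }i<j\}.
\]
Let $V=\sum_{i<j}V_{ij}(x_i-x_j)$, where each $V_{ij}\ge0$ satisfies \eqref{eq:V}. This is a case of Example 1, although the obstacle is unbounded and $V$ need not tend to zero at infinity. Theorem \ref{th:sch} with $d=5$ gives
\[
\|1_{|x|<a}\,\e^{-\ii tH}\,1_{|x|<b}\|\le C_\mu\,(ab/|t|)^\mu.
\]
The constant is independent of $N$, of the radii $a_{ij}$, and of the strength of the interaction.

\subsection{Example 3: \textnormal{Metrics with no limit at infinity.}}

Let $Y$ be a compact manifold of dimension $n-1\ge2$. Equip $\R_+\times Y$ with a metric $\mathrm dr^2+r^2g_r$, where the metrics $g_r$ all have the same volume form. Assume that $r^{2-\mu}g_r$ is nondecreasing for some $\mu\in(0,2]$. For smooth metrics this says that the principal curvatures of the level sets of $r$ are at least $\mu/(2r)$.

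The Friedrichs Laplacian is unitarily equivalent to $-\partial_r^2+r^{-2}(-\Delta_{g_r}+c_n)$. So Theorems \ref{th:main} and \ref{th:sch} apply, with $\omega=r^{-\mu}$ and $d=n$. In particular the Kato-Jensen estimate holds if $n=3$ and $\mu>3/2$. No bound on the sectional curvature is required, and for $\mu<2$ the family $g_r$ need not converge, or even stay bounded, as $r\to\infty$.

\section{Appendix}

The following fact about Laplace transforms was used in Section \ref{s:mon}.

\begin{lemma}\label{lm:app}
Let $\eta\in C^1[0,\infty)$ be positive, convex and nonincreasing, with $\eta(0)=1$. Let $\mathcal L(z)=\int_0^\infty\e^{-zs}\eta(s)\dd s$. Then for $\re z>0$
\[
0<|\mathcal L(z)|\le2/|z|,\qquad\re\big(1/\mathcal L(z)\big)\ge\re z.
\]
\end{lemma}

\begin{proof}
We have $z\mathcal L(z)=1+\int_0^\infty\e^{-zs}\eta'(s)\dd s$. So $|z\mathcal L(z)|\le2$, and $x\mathcal L(x)\to1$ as $x\to+\infty$. For $x>0$ the function $\e^{-xs}\eta(s)$ is convex and integrable, so its cosine transform is nonnegative by P\'olya's criterion. By the minimum principle, $\re\mathcal L>0$ in the right half-plane.

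Thus $1/\mathcal L$ is holomorphic with positive real part. By the Herglotz representation, $\re(1/\mathcal L(z))$ is the sum of $c\re z$ and of the Poisson integral of a nonnegative measure, where $c=\lim_{x\to\infty}1/(x\mathcal L(x))=1$.
\end{proof}

\end{document}
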